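\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\dd}{\mathbb D}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\tb}{\widetilde\beta}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Rectifiability and harmonic measure in every codimension]
{Rectifiability and harmonic measure in every codimension: minimal submanifolds of hyperbolic space}
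\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize rectifiability and uniform rectifiability of $k$-dimensional subsets of $\R^n$, for all $1\le k<n$, in terms of harmonic measure. The measures used are the exit distributions of Brownian motion on $(k+1)$-dimensional minimal submanifolds of the hyperbolic space bounded by $\R^n$. A set of finite $H^k$ measure is purely unrectifiable if and only if all of them vanish on it. An Ahlfors-David regular set is uniformly rectifiable if and only if, at each location and scale, one of them gives it a definite mass. We also prove a theorem of F. and M. Riesz type for minimal submanifolds of finite density, with no hypothesis on their topology or boundary regularity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the theorem of F. and M. Riesz \cite{R}, harmonic measure and arclength have the same null sets on a rectifiable Jordan curve. Neither the topological hypothesis \cite{BJ} nor the restriction to the plane \cite{W}, \cite{Z} can simply be dropped. The converse implication is more robust. For any domain in $\R^n$, if harmonic measure is absolutely continuous on a set of finite $H^{n-1}$ measure, then it is rectifiable there \cite{seven}, and there are scale-invariant versions in terms of uniform rectifiability \cite{HLMN}, \cite{AHMMT}. All of this concerns codimension one, since Brownian motion in $\R^n$ does not hit sets of finite $H^{n-2}$ measure. This leaves the problem, pursued in \cite{DFM}, \cite{DEM}, \cite{DM}, \cite{F}, of finding a harmonic measure that characterizes rectifiability in higher codimension.

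In this paper we give a solution for all $1\le k<n$. Regard $\R^n$ as the boundary of the upper half-space $\HH=\HH^{n+1}$ with its hyperbolic metric. Brownian motion on a $(k+1)$-dimensional minimal submanifold $\Sigma$ of $\HH$, started at $p$, converges to a point of $\R^n$. We denote the law of that point by $\omega^p_\Sigma$, and for Borel sets $F\subset\R^n$ we put
$$\omega_*^r(F):=\sup\big\{\omega^p_\Sigma(F):\ \Sigma\text{ minimal},\ p\in\Sigma\text{ at height }r\big\}.$$
The scale-invariant form of our results is the following. The terminology is explained in Subsection \ref{ssdef}.

\begin{theorem}\label{tUR}
Let $1\le k<n$, and let $E\subset\R^n$ be $k$-dimensional Ahlfors-David regular. The following are equivalent.
\begin{enumerate}
\item $E$ is uniformly rectifiable.
\item For each $\eta>0$ there is $c>0$ such that $\omega_*^r(F)\ge c$ whenever $F$ is a Borel subset of a surface ball $\Delta(x,r)$ and $H^k(F)\ge\eta r^k$.
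\item There is $c>0$ such that $\omega_*^r(\Delta(x,r))\ge c$ for every surface ball.
\end{enumerate}
\end{theorem}

\begin{remark}
The bound $\omega_*^r(F)\le Cr^{-k}H^k(F)$ always holds (Lemma \ref{lfrost}), so (2) is an $A_\infty$ type equivalence between $\omega_*^r$ and surface measure. A supremum appears because $E$ may be a Cantor set, and need not bound anything. No connectivity is assumed, even when $k=n-1$.
\end{remark}

There is also a qualitative version, which requires no regularity. A set of $\sigma$-finite $H^k$ measure is purely $k$-unrectifiable if and only if it is null for every $\omega^p_\Sigma$ (Corollary \ref{cpure}). This comes from a structure theorem for the harmonic measure of an arbitrary minimal submanifold (Theorem \ref{tstruct}), which also yields an analogue of the Riesz theorem (Theorem \ref{triesz}).

Let us compare these statements with earlier work. For a regular set $E$ of dimension $k<n-1$, David, Feneuil and Mayboroda \cite{DFM} constructed elliptic measures for degenerate operators whose coefficients are modeled on a power of the distance to $E$. For the operators built from regularized distances, uniform rectifiability implies the $A_\infty$ property \cite{DM}, \cite{F}. The converse fails for a special value of the regularization parameter, where $A_\infty$ holds for every regular set \cite{DEM}. Feneuil and Li \cite{FL} characterized uniform rectifiability in any codimension by a Carleson estimate for a Green function. We know of no published characterization by harmonic measure when $k<n-1$, either for regular sets or for general sets of finite measure. Our measures are different from those of \cite{DFM}, and we make no claim about the converse for those operators.

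On the hyperbolic side, complete minimal varieties with prescribed ideal boundary were constructed by Anderson \cite{An}. Their behavior at infinity has mostly been studied for boundaries of class $C^1$ or better; see \cite{HL}, \cite{Be}. The work closest to ours in spirit is that of Bishop, which concerns curves. He used the convex hull boundary of a quasicircle in \cite{B1} to estimate Hausdorff dimension, and in \cite{B2} he characterized Weil-Petersson curves both by $\beta$-numbers and by the total curvature of a minimal surface.

\subsection{Notation and Definitions}\label{ssdef}

\begin{itemize}
\item The integers $1\le k<n$ are fixed. The constants $c,C$ depend only on $n$ and on the constants in the hypotheses at hand. The symbols $\lesssim$ and $\approx$ have the corresponding meaning.
\item Points of $\HH$ are written $X=(x,y)$, where $x\in\R^n$, and $y>0$ is the \emph{height}. The metric is $g_\HH=(dx^2+dy^2)/y^2$, with distance $d$ and balls $B_\HH(X,R)$. Norms $|X-\xi|$ are Euclidean, and $B(x,r)$ is an open Euclidean ball of $\R^n$.
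\item $H^k$ is Hausdorff measure. A set is \emph{rectifiable} if it is covered, up to an $H^k$-null set, by countably many Lipschitz images of $\R^k$. It is \emph{purely unrectifiable} if it meets each such image in a null set.
\item A measure $\nu$ on $\R^n$ has \emph{growth} $\Lambda$ if $\nu(B(x,r))\le\Lambda r^k$ for all $x$ and $r$. Its \emph{upper density} at $x$ is $\limsup_{r\to0}r^{-k}\nu(B(x,r))$.
\item We often use the density theorem \cite[Theorem 6.9]{M}. If the upper density of a Radon measure $\nu$ is at most $\lambda$ on a Borel set $A$, then $\nu(A)\le C\lambda H^k(A)$. If it is at least $\lambda$ on $A$, then $\nu(A)\ge c\lambda H^k(A)$.
\end{itemize}

\begin{definition}(\textbf{Minimal submanifolds, harmonic measure}).
A \emph{minimal submanifold} is a connected $(k+1)$-manifold $\Sigma$ without boundary, together with a proper minimal immersion $f:\Sigma\to\HH$. Functions and sets in $\HH$ are pulled back to $\Sigma$ without mention. We write $V$ and $\LL$ for the volume and the Laplacian of the induced metric. Let $B_t$ be the diffusion with generator $\LL$ started at $p\in\Sigma$, and let $X_t=(x_t,y_t):=f(B_t)$. By Lemma \ref{lexit}, $X_t$ converges to a point $X_\infty\in\R^n$. Its law is the \emph{harmonic measure} $\omega^p=\omega^p_\Sigma$. By Harnack's inequality, its null sets do not depend on $p$. The Green operator
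$$Gh(p):=\EE^p\int_0^\infty h(B_t)\,dt,\qquad h\ge0,$$
is symmetric with respect to $V$.
\end{definition}

\begin{definition}(\textbf{Regularity, uniform rectifiability}).
A closed set $E$ is \emph{Ahlfors-David regular} (ADR) if $\sigma:=H^k|_E$ satisfies $\sigma(\Delta(x,r))\approx r^k$ for every \emph{surface ball} $\Delta(x,r):=E\cap B(x,r)$, where $x\in E$ and $0<r<\diam E$. For a measure $\nu$, set
\begin{equation}\label{ebeta}
\beta_\nu(x,r)^2:=\inf_L\ r^{-k-2}\int_{B(x,r)}\dist(\zeta,L)^2\,d\nu(\zeta),
\end{equation}
where $L$ runs over the affine $k$-planes. An ADR set is \emph{uniformly rectifiable} (UR) if, for every surface ball,
\begin{equation}\label{eUR}
\int_{\Delta(x,r)}\int_0^r\beta_\sigma(\xi,s)^2\,\frac{ds}s\,d\sigma(\xi)\le Cr^k .
\end{equation}
See \cite{DS1}, \cite{DS2} for equivalent conditions.
\end{definition}

An ADR set carries a grid $\dd$ of dyadic cubes \cite{DS1}. A cube $Q$ of generation $j$ has length $\ell(Q)=2^{-j}$ and a center $x_Q$, with $\Delta(x_Q,c\ell(Q))\subset Q\subset B(x_Q,C_0\ell(Q))$. We let $\dd_Q$ consist of $Q$ and its descendants. A \emph{tree} is a family of cubes with a largest element, its \emph{top}, which contains all the cubes lying between any of its members and the top. We shall use three known results.

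\begin{lemma}[{\cite{AT}}]\label{lAT}
Let $\nu$ be a finite Borel measure. Suppose that at $\nu$-a.e.\ $x$ its upper density is positive and finite, and $\int_0^1\beta_\nu(x,r)^2\,dr/r<\infty$. Then $\nu$ is carried by a rectifiable set.
\end{lemma}

\begin{lemma}[{\cite[Lemma IV.1.12]{DS2}}]\label{lJN}
Let $E$ be ADR and $\alpha:\dd\to[0,\infty)$. Suppose that there are $N,c>0$ such that, for every $R\in\dd$, we have $\sum_{Q\in\dd_R}\alpha(Q)1_Q\le N$ on a subset of $R$ of measure at least $c\sigma(R)$. Then $\sum_{Q\in\dd_R}\alpha(Q)\sigma(Q)\le C\sigma(R)$ for every $R$.
\end{lemma}

\begin{lemma}[Corona decomposition \cite{DS1}]\label{lcorona}
Let $E$ be UR, $Q_0\in\dd$ and $\kappa>0$. Then $\dd_{Q_0}$ can be partitioned into trees with the following properties.
\begin{enumerate}
\item The sum of $\sigma(R)$ over the tops $R$ is at most $M_0\sigma(Q_0)$, where $M_0$ depends only on $\kappa$, $n$ and the constants of $E$.
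\item For each tree there is a $\kappa$-Lipschitz graph $\Gamma$ over a $k$-plane such that $\dist(x,\Gamma)\le C_0\ell(Q)$ whenever $Q$ is in the tree and $x\in Q$.
\end{enumerate}
\end{lemma}

Here each ``bad'' cube of \cite{DS1} is counted as a tree with one element, for which $\Gamma$ is any $k$-plane through its center.

\subsection{Statement of the Main Results}

Besides Theorem \ref{tUR}, we prove the following.

\begin{theorem}\label{tstruct}
Let $\Sigma$ be any minimal submanifold, let $p\in\Sigma$ have height $1$, and let $\omega=\omega^p$. Then $\omega$ has growth $C(n)$. Moreover, there is a rectifiable Borel set $F$ such that $\omega|_F$ and $H^k|_F$ are mutually absolutely continuous, while $\omega(A\setminus F)=0$ for every Borel set $A$ of $\sigma$-finite $H^k$ measure.
\end{theorem}

\begin{corollary}\label{cpure}
A Borel set $A\subset\R^n$ of $\sigma$-finite $H^k$ measure is purely unrectifiable if and only if $\omega^p_\Sigma(A)=0$ for every minimal submanifold $\Sigma$ and every $p\in\Sigma$.
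\end{corollary}

The \emph{ideal boundary} $\partial\Sigma$ is the set of $\xi\in\R^n$ which are limits of points $(x_j,y_j)\in f(\Sigma)$. The \emph{conical boundary} $\partial_c\Sigma$ consists of those $\xi$ for which the points can be chosen with $\sup_j|x_j-\xi|/y_j<\infty$.

\begin{theorem}\label{triesz}
Let $\Sigma$ be a minimal submanifold.
\begin{enumerate}
\item Suppose that $\liminf_{R\to\infty}e^{-kR}\,V(B_\HH(Z,R))<\infty$ for some $Z\in\HH$. Then $\partial_c\Sigma$ is rectifiable, and $\omega^p$ and $H^k|_{\partial_c\Sigma}$ are mutually absolutely continuous.
\item Suppose that $V(B_\HH(Z,R))\le\Lambda e^{kR}$ for all $Z$ and $R$. Suppose also that $d((x,r),f(\Sigma))\le R_0$ whenever $x\in\partial\Sigma$ and $0<r<\diam\partial\Sigma$. Then $\partial\Sigma$ is ADR and UR, with constants depending only on $n$, $\Lambda$ and $R_0$.
\end{enumerate}
\end{theorem}

The hypothesis of (1) is known as finite density. It plays the role of finite length in the Riesz theorem. Indeed, when $\Sigma$ is smooth up to the boundary, the limit is a multiple of the $k$-volume of its boundary as seen from $Z$; see \cite{Be}.

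\section{Outline of the Proof}

For $\xi\in\R^n$ let $P_\xi(X):=y/|X-\xi|^2$. The function $P_\xi^k$ is superharmonic on every minimal submanifold. Its Laplacian at $q$ measures the squared distance from $\xi$ to the $k$-sphere which bounds the totally geodesic plane tangent to $\Sigma$ at $q$. Computations of this kind are classical \cite{CG}. Averages of powers of $P_\xi$ against conformal densities are used to study Kleinian groups and minimal submanifolds in \cite{CMW}, \cite{FrL}.

We use the superharmonicity twice. First, in Section \ref{sfund}, it gives a monotone substitute for the density $r^{-k}\omega(B(\xi,r))$. Consequently, if the upper density at $\xi$ is positive, Brownian motion visits the region above $\xi$ at height $r$ with probability $\gtrsim r^k$, at \emph{every} scale. Second, in Section \ref{ssq}, we integrate $P_\xi^k$ against a measure of growth $\Lambda$. The result is a \emph{bounded} superharmonic function, so its Laplacian has bounded Green potential. This is a square function estimate for approximation by spheres, and an absorption argument replaces spheres by planes. Section \ref{sconv} deduces all of the rectifiability conclusions.

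For the opposite direction we must produce minimal submanifolds. In Section \ref{sbp} we show that UR sets have big pieces of $(1+\eps)$-bi-Lipschitz images of $\R^k$, for every $\eps$. The proof is an induction over the layers of a corona decomposition, as in the construction of bi-Lipschitz pieces in \cite{DS1}. Only small-constant geometry is used at each step, as in the bootstrapping of Carleson measures in \cite{LM}, \cite{HM}. Such nearly flat surfaces bound smooth minimal submanifolds (Appendix \ref{app}), whose harmonic measure belongs to $A_\infty$ (Section \ref{sdirect}).

\section{Basic estimates for harmonic measure}\label{sfund}

Fix a minimal submanifold $\Sigma$. By minimality, if $u$ is a smooth function on $\HH$, then $\LL u$ is the trace of $\Hess u$ over the tangent space of $\Sigma$.

Put $P_\infty(X):=y$. For $\xi\in\R^n\cup\{\infty\}$, the function $b=-\log P_\xi$ is a Busemann function. Thus $v_\xi:=-\nabla b$ is the unit vector pointing towards $\xi$, and $\Hess b=g_\HH-db\otimes db$. For $q\in\Sigma$, let $s_\xi(q)\in[0,1]$ be the length of the component of $v_\xi$ normal to $\Sigma$. Then $\LL b=k+s_\xi^2$ and $|\nabla^\Sigma b|^2=1-s_\xi^2$, so that
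\begin{equation}\label{eLP}
\LL P_\xi^a=-a\big[(k-a)+(a+1)s_\xi^2\big]P_\xi^a,\qquad a>0 .
\end{equation}
We also use that $\LL h=(k+1)h$ whenever $\Hess h=h\,g_\HH$. This applies to $h=\cosh d(Z,\cdot)$, for which $|\nabla h|^2=h^2-1$. It also applies to the hyperbolic sine of the signed distance to a totally geodesic hyperplane, for which $|\nabla h|^2=h^2+1$.

\begin{lemma}\label{lexit}
The process $B_t$ does not explode, and $X_t$ converges almost surely to a point of $\R^n$. For $M\ge2$,
\begin{equation}\label{eexit}
\PP\big(|x_t-x_0|<My_0\text{ for all }t\big)\ge1-CM^{-1/2}.
\end{equation}
The expected time at which $d(X_t,X_0)$ first equals $\log2$ is at least $1/(5k+5)$.
\end{lemma}

\begin{proof}
Let $h=\cosh d(X_0,\cdot)$. Then $e^{-(k+1)t}h(X_t)$ is a non-negative local martingale. Since $f$ is proper, there is no explosion. By \eqref{eLP}, $\LL y^{1/2}\le-\frac14y^{1/2}$. Hence $y_t^{1/2}$ is a non-negative supermartingale whose expectation tends to $0$, and $y_t\to0$ almost surely. In particular,
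$$\tau_r:=\inf\{t:y_t=r\}<\infty,\qquad 0<r\le y_0 .$$

To prove \eqref{eexit}, normalize so that $X_0=(0,1)$. The hyperbolic Hessian of $|x|^2$ is at most $(2y^2+4y|x|)g_\HH$. Therefore
$$v:=|x|^2/M^2+24(k+1)(y/M)^{1/2}$$
satisfies $\LL v\le0$ in the box $\{|x|<M,\ y<M\}$. On the sides and top of the box, $v\ge1$. So the probability of leaving the box is at most $v(X_0)=CM^{-1/2}$.

Applying \eqref{eexit} at the time $\tau_r$, with $M=r^{-1/2}$, shows that the oscillation of $x_t$ after $\tau_r$ exceeds $2\sqrt r$ with probability at most $Cr^{1/4}$. Thus $X_t$ converges.

Finally, let $T$ be the time in the last assertion. It is finite, and $\cosh\log2=5/4$. Dynkin's formula for $h$ gives $\frac14\le\frac54(k+1)\,\EE T$.
\end{proof}

\begin{lemma}\label{lfrost}
If $\xi\in\R^n$ and $0<r\le y_0$, then
\begin{equation}\label{ehit}
\omega^p(B(\xi,r))\le\PP\big(|X_t-\xi|\le r\text{ for some }t\big)\le Cr^kP_\xi(X_0)^k .
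\end{equation}
For every $r>0$, this probability is at most $C(r/y_0)^k$. Consequently $\omega^p(A)\le Cy_0^{-k}H^k(A)$ for all Borel sets $A$.
\end{lemma}

\begin{proof}
The first inequality is clear. If $|X_0-\xi|<2r$, then $rP_\xi(X_0)\ge1/4$ and the second is trivial. Otherwise, let
$$h(X):=\frac{|X-\xi|^2-r^2}{2ry},\qquad \phi(h):=\int_h^\infty(1+s^2)^{-(k+1)/2}\,ds .$$
The function $h$ is the hyperbolic sine of the signed distance to the hemisphere $\{|X-\xi|=r\}$. Where $h\ge0$ we have $\phi''(h)\ge0$, and hence
$$\LL\,\phi(h)\le(k+1)h\,\phi'(h)+(1+h^2)\,\phi''(h)=0 .$$
So the probability of reaching $\{h=0\}$ is at most $\phi(h(X_0))/\phi(0)\le Ch(X_0)^{-k}$. Since $h(X_0)\ge3/(8rP_\xi(X_0))$, we obtain \eqref{ehit}. The remaining assertions follow because $P_\xi(X_0)\le1/y_0$, the case $r>y_0$ being trivial.
\end{proof}

For the rest of this section, $p$ has height $1$ and $\omega=\omega^p$. By \eqref{eLP}, $P_\xi(X_t)^k$ is a non-negative supermartingale. Hence
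$$D_r(\xi):=\EE\,P_\xi(X_{\tau_r})^k,\qquad 0<r\le1,$$
decreases as $r$ decreases. Let $D(\xi)$ be its limit as $r\to0$. Each $D_r$ is continuous, so the sets
$$F_\theta:=\{\xi\in\R^n:D(\xi)\ge\theta\},\qquad\theta>0,$$
are closed.

\begin{lemma}\label{ldens}
At every $\xi\in\R^n$, the upper density of $\omega$ is at most $CD(\xi)$. For each $\theta>0$ there are $K_\theta,c_\theta>0$, depending only on $\theta$ and $n$, such that for $\xi\in F_\theta$ and $0<r\le1$,
\begin{equation}\label{evisit}
\PP\big(|x_{\tau_r}-\xi|<K_\theta r\big)\ge\tfrac12\theta r^k,\qquad \omega(B(\xi,r))\ge c_\theta r^k .
\end{equation}
\end{lemma}

\begin{proof}
The strong Markov property at $\tau_r$ and \eqref{ehit} give $\omega(B(\xi,r))\le Cr^kD_r(\xi)$. This proves the first assertion.

Let $\lambda_r$ be the law of $x_{\tau_r}$. By Lemma \ref{lfrost}, $\lambda_r(B(\xi,R))\le CR^k$ for $R\ge r$. Summing over dyadic annuli, we find for $K\ge1$ that
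$$D_r(\xi)=\int\frac{r^k\,d\lambda_r(\zeta)}{(r^2+|\zeta-\xi|^2)^k}\le r^{-k}\lambda_r(B(\xi,Kr))+CK^{-k}.$$
On $F_\theta$ we have $D_r\ge\theta$, so the first bound in \eqref{evisit} holds for large $K_\theta$. By \eqref{eexit}, with a fixed large $M$, it implies $\omega(B(\xi,(K_\theta+M)r))\ge\theta r^k/4$. This gives the second bound.
\end{proof}

\section{A square function estimate}\label{ssq}

Throughout this section $\nu$ is a measure on $\R^n$ of growth $\Lambda$. It need not be related to $\Sigma$. Note that $\beta_\nu^2\le\Lambda$. Define a function on $\Sigma$ by
$$W_\nu:=\int s_\zeta^2\,P_\zeta^k\,d\nu(\zeta).$$

\begin{lemma}\label{lGW}
$GW_\nu\le C\Lambda$ everywhere on $\Sigma$.
\end{lemma}

\begin{proof}
Let $U:=\int P_\zeta^k\,d\nu(\zeta)$. Summing over annuli gives $0\le U\le C\Lambda$ on $\HH$. The hyperbolic derivatives of $P_\zeta^k$ are bounded by multiples of $P_\zeta^k$, so we may differentiate under the integral. By \eqref{eLP}, $-\LL U=k(k+1)W_\nu$. It\^o's formula gives $k(k+1)GW_\nu\le U$.
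\end{proof}

Define $\tb_\nu(x,r)$ as in \eqref{ebeta}, but with the infimum taken over all $k$-planes and all round $k$-spheres of radius at least $r$. For $K\ge2$, let
$$\mathcal R_K(\xi,r):=\{(x,y)\in\HH:\ |x-\xi|\le Kr,\ r\le y\le Kr\}.$$

\begin{lemma}\label{lsphere}
If $q\in\Sigma$ and $f(q)\in\mathcal R_K(\xi,r)$, then $\tb_\nu(\xi,r)^2\le C_KW_\nu(q)$.
\end{lemma}

\begin{proof}
Let $X=(x,y)=f(q)$, and let $T$ be the tangent space of $\Sigma$ at $q$. The set $S:=\{\zeta\in\R^n:v_\zeta\in T\}$ is the boundary of a totally geodesic $(k+1)$-plane through $X$. It is therefore a $k$-plane, or a $k$-sphere of radius at least $y\ge r$.

Identify unit vectors at $X$ with Euclidean unit vectors. Then $v_\infty$ is the vertical vector $e$, and $v_\zeta=e-2y(X-\zeta)/|X-\zeta|^2$. Hence
$$|v_\zeta-v_{\zeta'}|=\frac{2y\,|\zeta-\zeta'|}{|X-\zeta|\,|X-\zeta'|},\qquad|v_\zeta-e|=\frac{2y}{|X-\zeta|}.$$
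Fix $\zeta\in B(\xi,r)$. Put $s=s_\zeta(q)$ and $K'=K+2$, so that $|X-\zeta|\le K'y$. We claim that $\dist(\zeta,S)\le C_Ksy$.

Suppose first that $s<1/(2K')$. There is a unit vector $v_{\zeta'}\in T$ with $|v_\zeta-v_{\zeta'}|\le2s$. Since $|v_\zeta-e|\ge2/K'$, we have $\zeta'\ne\infty$. Then
$$|\zeta-\zeta'|\le sK'|X-\zeta'|\le sK'\big(K'y+|\zeta-\zeta'|\big),$$
so $|\zeta-\zeta'|\le2K'^2sy$. Suppose now that $s\ge1/(2K')$. Choose a unit vector $v_{\zeta'}\in T$ with $v_{\zeta'}\cdot e\le0$. Then $|X-\zeta'|\le\sqrt2\,y$, so $\dist(\zeta,S)\le(K'+2)y\le C_Ksy$. This proves the claim.

Finally, $y\le Kr$, and $P_\zeta(X)^k\ge c_Kr^{-k}$ for $\zeta\in B(\xi,r)$. Squaring the claim and integrating proves the lemma.
\end{proof}

The next lemma passes from spheres to planes. The point is that a sphere looks flatter at smaller scales.

\begin{lemma}\label{lplane}
Suppose that $\nu(B(\xi,r))\ge\theta r^k$ for all $0<r<r_0$. Then, with $C=C(n,\Lambda,\theta)$,
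$$\int_0^{r_0}\beta_\nu(\xi,r)^2\,\frac{dr}r\le C+C\int_0^{r_0}\tb_\nu(\xi,r)^2\,\frac{dr}r .$$
\end{lemma}

\begin{proof}
We first show that, for $0<\rho<1$ and $r<r_0$,
\begin{equation}\label{econtr}
\beta_\nu(\xi,\rho r)\le C_1\rho\,\beta_\nu(\xi,r)+C_\rho\,\tb_\nu(\xi,r),
\end{equation}
with $C_1$ independent of $\rho$. We may take $r=1$. Let $L$ be a $k$-plane, and let $S$ be a $k$-sphere with center $z$ and radius $R\ge1$. Let $b_L$ and $b_S$ be the norms of $\dist(\cdot,L)$ and $\dist(\cdot,S)$ in $L^2(B(\xi,1),\nu)$. Planes are limits of spheres, so it is enough to prove \eqref{econtr} with $b_L$ and $b_S$ on the right.

We claim that
\begin{equation}\label{ecurv}
1/R\le C(b_L+b_S).
\end{equation}
Let $\delta>2\theta^{-1/2}(b_L+b_S)$. Let $A$ be the set of points of $B(\xi,1)$ within distance $\delta$ of both $L$ and $S$. By Chebyshev's inequality, $\nu(A)\ge\theta/2$. If $\zeta'$ is the projection onto $L$ of a point of $A$, then
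$$\big||\zeta'-z|^2-R^2\big|\le w:=4\delta(R+\delta).$$
On $L$, the function $|\cdot-z|^2$ differs by a constant from $|\cdot-z'|^2$, where $z'$ is the projection of $z$. So $\zeta'$ lies within $\sqrt w$ of a fixed $(k-1)$-sphere of $L$, possibly of radius zero. Note that $\delta\le\sqrt w$. If $w\le1$, we can therefore cover $A$ by $Cw^{-(k-1)/2}$ balls of radius $\sqrt w$, and $\theta/2\le C\Lambda\sqrt w$. Thus $w\ge c$ in all cases. If $\delta\le1$, this gives $8\delta R\ge c$. If $\delta>1$, then $1/R\le\delta$ trivially. This proves \eqref{ecurv}.

If $S$ meets $B(\xi,2\rho)$, let $L'$ be its tangent plane at a point of that ball. Then $S\cap B(\xi,2\rho)$ lies within $8\rho^2/R$ of $L'$. Otherwise, let $L'$ be any $k$-plane through $\xi$. Considering separately the points with $\dist(\zeta,S)\le\rho$ and those with $\dist(\zeta,S)>\rho$, we obtain
$$\dist(\zeta,L')\le3\dist(\zeta,S)+8\rho^2/R,\qquad\zeta\in B(\xi,\rho).$$
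Hence $\beta_\nu(\xi,\rho)\le3\rho^{-1-k/2}b_S+8\Lambda^{1/2}\rho/R$, and \eqref{econtr} follows from \eqref{ecurv}.

Now fix $\rho$ with $C_1\rho\le1/2$, and take the norm of \eqref{econtr} in $L^2((\epsilon,r_0),dr/r)$. Since $\beta_\nu$ is bounded, the first term on the right can be absorbed, at the cost of a constant coming from the scales $\rho r_0<r<r_0$. Then let $\epsilon\to0$.
\end{proof}

\begin{proposition}\label{psq}
Let $\mathfrak m$ be a measure on $\Sigma$, and let $A\subset\R^n$ be a Borel set. Suppose that
$$\mathfrak m(\mathcal R_K(\xi,r))\ge\theta r^k,\qquad\nu(B(\xi,r))\ge\theta r^k,\qquad\text{for }\xi\in A,\ 0<r<r_0 .$$
Then, with $C=C(n,\Lambda,\theta,K)$,
$$\int_A\int_0^{r_0}\beta_\nu(\xi,r)^2\,\frac{dr}r\,d\nu(\xi)\le C\nu(A)+C\int_\Sigma W_\nu\,d\mathfrak m .$$
\end{proposition}

\begin{proof}
By Lemma \ref{lsphere},
$$\tb_\nu(\xi,r)^2\le Cr^{-k}\int_{\mathcal R_K(\xi,r)}W_\nu\,d\mathfrak m .$$
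A fixed point $(x,y)$ belongs to $\mathcal R_K(\xi,r)$ only if $y/K\le r\le y$ and $|\xi-x|\le Kr$. This set of pairs $(\xi,r)$ has bounded measure with respect to $r^{-k-1}\,d\nu\,dr$. Apply Fubini's theorem, and then Lemma \ref{lplane}.
\end{proof}

\begin{corollary}\label{csq}
Let $p$ have height $1$, and let $A\subset F_\theta$ be a Borel set. Suppose that $\nu(B(\xi,r))\ge\theta'r^k$ for $\xi\in A$ and $0<r<1$. Then
$$\int_A\int_0^1\beta_\nu(\xi,r)^2\,\frac{dr}r\,d\nu(\xi)\le C(n,\Lambda,\theta,\theta')\,\big(1+\nu(A)\big).$$
\end{corollary}

\begin{proof}
Let $\mathfrak m$ be the expected occupation measure of $B_t$. By Lemma \ref{lGW},
$$\int W_\nu\,d\mathfrak m=GW_\nu(p)\le C\Lambda .$$
Let $\xi\in A$ and $r<1/2$. By \eqref{evisit}, with probability at least $\theta r^k$ we have $|x_{\tau_{2r}}-\xi|<2K_\theta r$. On this event the ball $B_\HH(X_{\tau_{2r}},\log2)$ lies in $\mathcal R_K(\xi,r)$, where $K=2K_\theta+4$. The strong Markov property and the last assertion of Lemma \ref{lexit} give $\mathfrak m(\mathcal R_K(\xi,r))\ge c\theta r^k$. Apply Proposition \ref{psq} with $r_0=1/2$. The scales $1/2\le r\le1$ contribute at most $\Lambda\nu(A)$.
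\end{proof}

\section{Harmonic measure implies rectifiability}\label{sconv}

\subsection{Proof of Theorem \ref{tstruct}}

The growth bound is contained in Lemma \ref{lfrost}. Let $F:=\{D>0\}=\bigcup_jF_{1/j}$. Off $F$, the upper density of $\omega$ is zero by Lemma \ref{ldens}. By the density theorem, $\omega(A\setminus F)=0$ whenever $H^k(A)$ is finite, and hence whenever it is $\sigma$-finite.

On $F_\theta$, the growth bound and \eqref{evisit} show that $\omega$ and $H^k$ are comparable. Corollary \ref{csq}, with $\nu=\omega$, shows that $\int_0^1\beta_\omega(\xi,r)^2\,dr/r<\infty$ for $\omega$-a.e.\ $\xi\in F_\theta$. Restricting $\omega$ to $F_\theta$ can only decrease the $\beta$-numbers. By the differentiation theorem, it preserves the upper density at almost every point of $F_\theta$. By Lemma \ref{lAT}, $\omega|_{F_\theta}$ is carried by a rectifiable set. Hence $F_\theta$ is rectifiable, and so is $F$. \qed

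\subsection{Proof that (3) implies (1) in Theorem \ref{tUR}}

Fix a surface ball $\Delta$. Dilations are isometries of $\HH$, so we may suppose that its radius is $1$. By (3), there are $\Sigma$ and $p$ at height $1$ such that $\omega=\omega^p$ satisfies $\omega(\Delta)\ge c_0$, for a uniform $c_0>0$.

By Lemma \ref{ldens} and the density theorem, $\omega(\Delta\setminus F_\theta)\le C\theta\sigma(\Delta)$. Fix $\theta$, uniformly, so that this is at most $c_0/2$. By Lemma \ref{lfrost}, the set $A:=\Delta\cap F_\theta$ then satisfies $\sigma(A)\gtrsim\omega(A)\ge c_0/2$. We apply Corollary \ref{csq} with $\nu=\sigma$, and then Chebyshev's inequality. Undoing the dilation, we find uniform $N$ and $c$ such that, for every surface ball,
\begin{equation}\label{ebig}
\sigma\Big(\Big\{\xi\in\Delta(x,r):\int_0^r\beta_\sigma(\xi,s)^2\,\frac{ds}s\le N\Big\}\Big)\ge cr^k .
\end{equation}

Let $C_2=C_0+2$ and $\alpha(Q):=\beta_\sigma(x_Q,C_2\ell(Q))^2$. For $\xi\in Q$, inclusion of balls gives
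$$\int_{\ell(Q)}^{2\ell(Q)}\beta_\sigma(\xi,s)^2\,\frac{ds}s\lesssim\alpha(Q)\lesssim\int_{2C_2\ell(Q)}^{4C_2\ell(Q)}\beta_\sigma(\xi,s)^2\,\frac{ds}s .$$
Every cube contains a surface ball of comparable size, and $\beta_\sigma$ is bounded. So \eqref{ebig} and the right hand inequality verify the hypothesis of Lemma \ref{lJN}. Its conclusion and the left hand inequality give \eqref{eUR}. \qed

\subsection{Proof of Theorem \ref{triesz}}

For $Z\in\HH$, let $h=\cosh d(Z,\cdot)$ and $u_Z:=h^{-k}$. Then
$$\rho_Z:=-\LL u_Z=k(k+1)h^{-k-2}\big(h^2-|\nabla^\Sigma h|^2\big)\ge k(k+1)h^{-k-2}.$$
Since $u_Z\le1$ and $u_Z(X_t)\to0$, we have $u_Z=G\rho_Z$. Integrate by parts against a cut-off function which equals $1$ on $B_\HH(Z,R-1)$ and is supported in $B_\HH(Z,R)$. Letting $R\to\infty$ gives
\begin{equation}\label{emass}
\int\rho_Z\,dV\le C\liminf_{R\to\infty}e^{-kR}\,V(B_\HH(Z,R)).
\end{equation}
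Under either hypothesis, therefore,
$$\mu_Z:=\int_\Sigma\omega^q\,\rho_Z(q)\,dV(q)$$
is a finite measure on $\R^n$, and $\mu_Z\ll\omega^p$. We claim that there is $M=M(n)$ such that
\begin{equation}\label{emu}
\mu_Z(B(x,My))\ge c\,u_Z(X)\qquad\text{for every }X=(x,y)\in f(\Sigma).
\end{equation}
Let $O:=f^{-1}(B_\HH(X,1))$. By the monotonicity formula \cite{An}, $V(O)\ge c$. Since $\rho_X\ge c$ on $O$, we have $G1_O\le Cu_X\le C$. By the strong Markov property and \eqref{eexit},
$$G1_O(q)\le C\,\PP^q(B_t\text{ hits }O)\le C\,\omega^q(B(x,My)).$$
Integrating against $\rho_Z\,dV$ and using the symmetry of $G$, we get
$$\mu_Z(B(x,My))\gtrsim\int_Ou_Z\,dV\gtrsim u_Z(X),$$
which is \eqref{emu}. Note that $u_Z(X)\approx y^k$ on Euclidean bounded sets.

\smallskip\noindent\textbf{Part (1).}
By \eqref{emu}, $\mu_Z$ has positive upper density at every point of $\partial_c\Sigma$. By the density theorem, $H^k|_{\partial_c\Sigma}$ is $\sigma$-finite, and $H^k|_{\partial_c\Sigma}\ll\mu_Z\ll\omega^p$.

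Next, by \eqref{eexit}, for each small $r=2^{-j}$ the event $|x_{\tau_r}-X_\infty|\le Mr$ has probability at least $1-CM^{-1/2}$. With at least the same probability, it occurs for infinitely many $j$. Letting $M\to\infty$ shows that $\omega^p(\partial_c\Sigma)=1$. Hence $\omega^p\ll H^k|_{\partial_c\Sigma}$ by Lemma \ref{lfrost}.

Finally, let $F$ be the set of Theorem \ref{tstruct} (after a dilation, $p$ has height $1$). Then $\partial_c\Sigma\setminus F$ is null for $\omega^p$, and therefore for $H^k$. So $\partial_c\Sigma$ is rectifiable.

\smallskip\noindent\textbf{Part (2).}
The set $E=\partial\Sigma$ is closed and carries every $\omega^q$. Consider a surface ball, which after a dilation is $\Delta=\Delta(x_0,1)$, and let $Z=(x_0,1)$. By \eqref{emass}, the mass of $\mu_Z$ is at most $C\Lambda$. By \eqref{emu} and the hypothesis on $R_0$, its upper density is at least $c$ on $\Delta$. Hence $H^k(\Delta)\le C$.

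For the lower bound, choose $q$ with $d(f(q),(x_0,s))\le R_0$, where $s=s(n,R_0)$ is so small that \eqref{eexit} gives $\omega^q(\Delta)\ge1/2$. By Lemma \ref{lfrost}, $H^k(\Delta)\ge c$. Thus $E$ is ADR.

Now let $\mathfrak m=u_Z\,dV$ and $r_0=e^{-R_0-1}$. For $\xi\in\Delta$ and $r<r_0$, choose $X\in f(\Sigma)$ within distance $R_0$ of $(\xi,r/r_0)$. Then $B_\HH(X,1)\subset\mathcal R_K(\xi,r)$ with $K=K(R_0)$, so $\mathfrak m(\mathcal R_K(\xi,r))\ge cr^k$. By Lemma \ref{lGW} and \eqref{emass},
$$\int W_\sigma\,d\mathfrak m=\int\rho_Z\,GW_\sigma\,dV\le C .$$
Proposition \ref{psq} and the boundedness of $\beta_\sigma$ give \eqref{eUR}. \qed

\section{Big pieces of nearly isometric images}\label{sbp}

\begin{proposition}\label{pbp}
Let $E$ be UR, and let $0<\eps<1/2$ and $\eta>0$. There is $\delta>0$ with the following property. If $Q_0\in\dd$ and $F\subset Q_0$ is a Borel set with $\sigma(F)\ge\eta\sigma(Q_0)$, then there is a $(1-\eps)^{-1}$-bi-Lipschitz map $\varphi:\R^k\to\R^n$ such that $\sigma(F\cap\varphi(\R^k))\ge\delta\sigma(Q_0)$.
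\end{proposition}

\begin{proof}
We regard $\R^k$ as a subspace of $\R^n$. Rigid motions are assumed to preserve orientation. Call $\Phi:\R^n\to\R^n$ \emph{$\eps$-rigid} if, near each point, it is the sum of a rotation and an $\eps$-Lipschitz map. Suppose that such a map is a rigid motion outside a compact set. Then it is a proper local homeomorphism, and hence a homeomorphism. Both $\Phi$ and $\Phi^{-1}$ are locally, and therefore globally, $(1-\eps)^{-1}$-Lipschitz. We shall take $\varphi=\Phi^{-1}|_{\R^k}$ for a suitable $\Phi$.

Apply Lemma \ref{lcorona} with $\kappa=\eps/12$. For $x\in Q\in\dd_{Q_0}$, let $N_Q(x)$ be the number of tops in $\dd_Q\setminus\{Q\}$ that contain $x$. We prove the following statement by induction on $j$.

\begin{quote}
$H(j)$: There is $L_j\ge2C_0$, and for each $\eta>0$ there is $\delta_j(\eta)>0$, with the following property. Let $Q\in\dd_{Q_0}$, and let $F\subset Q$ be a Borel set with $\sigma(F)\ge\eta\sigma(Q)$ and $N_Q\le j$ on $F$. Then some $\eps$-rigid map $\Phi$, which is a rigid motion outside $B(x_Q,L_j\ell(Q))$, satisfies $\sigma(F\cap\Phi^{-1}(\R^k))\ge\delta_j(\eta)\sigma(Q)$.
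\end{quote}

The constants will not depend on $Q_0$. This suffices: since $\int_{Q_0}N_{Q_0}\,d\sigma\le M_0\sigma(Q_0)$, we have $N_{Q_0}\le2M_0/\eta$ on at least half of the set in the proposition.

The statement $H(-1)$ is vacuous, and we set $L_{-1}=2C_0$. Assume $H(j-1)$, write $L=L_{j-1}$, and let $Q$ and $F$ be as in $H(j)$. Let $\Gamma$ be the graph of the tree containing $Q$. After a rigid motion,
$$\Gamma=\{z:\ z-a(z)\in\R^k\},$$
where $a:\R^n\to(\R^k)^\perp$ is $\kappa$-Lipschitz and depends only on the projection of $z$ onto $\R^k$. Note that $\dist(z-a(z),\R^k)\le2\dist(z,\Gamma)$.

Let $\mathcal F$ be the family of maximal tops in $\dd_Q\setminus\{Q\}$, and let $Z:=Q\setminus\bigcup_{R\in\mathcal F}R$. Then $Z\subset\Gamma$, and the parent of each $R\in\mathcal F$ lies in the tree of $Q$.

We write $\chi_{z,s}$ for the radial $(1/s)$-Lipschitz function which equals $1$ on $B(z,s)$ and vanishes outside $B(z,2s)$. If $b$ is $\lambda$-Lipschitz, then $\chi_{z,s}\cdot(b-b(z))$ is $3\lambda$-Lipschitz.

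\smallskip\noindent\textbf{Case 1}: $\sigma(F\cap Z)\ge\eta\sigma(Q)/2$. The map
$$\Phi(z):=z-a(x_Q)-\chi_{x_Q,C_0\ell(Q)}(z)\big(a(z)-a(x_Q)\big)$$
is $\eps$-rigid. It is a translation outside $B(x_Q,2C_0\ell(Q))$, and it sends $Z$ into $\R^k$.

\smallskip\noindent\textbf{Case 2}: $\sigma(F\cap Z)<\eta\sigma(Q)/2$. Then the cubes $R\in\mathcal F$ with $\sigma(F\cap R)\ge\eta\sigma(R)/4$ have total measure at least $\eta\sigma(Q)/4$. Fix $M$ with $30/\log M<\eps$. By the Vitali covering lemma and the ADR property, we can select finitely many of these cubes $R_i$, with centers $x_i$ and lengths $\ell_i$, with the following two properties. Setting $\rho_i:=ML\ell_i$, the closed balls $\overline B(x_i,4\rho_i)$ are disjoint, and
\begin{equation}\label{evitali}
\sum_i\sigma(R_i)\ge c(ML)^{-k}\eta\,\sigma(Q).
\end{equation}
We now define a map away from the cubes $R_i$, a map near each of them, and a transition between the two.

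The function $\tilde a:=a-\sum_i\chi_{x_i,2\rho_i}\cdot(a-a(x_i))$ is $4\kappa$-Lipschitz. Hence
$$\Phi_0(z):=z-\tilde a(x_Q)-\chi_{x_Q,5ML\ell(Q)}(z)\big(\tilde a(z)-\tilde a(x_Q)\big)$$
is $\eps$-rigid. It is a translation outside $B(x_Q,10ML\ell(Q))$. On $B(x_i,2\rho_i)$ it equals the translation $T_iz:=z-a(x_i)$, and
$$\dist(T_ix_i,\R^k)\le2\dist(x_i,\Gamma)\le4C_0\ell_i\le2L\ell_i .$$

Since $N_{R_i}\le j-1$ on $F\cap R_i$, we may apply $H(j-1)$ to this set. We obtain a map $\Phi_i$ which equals a rigid motion $S_i$ outside $B(x_i,L\ell_i)$. The map $\Phi_i$ is $2$-Lipschitz and sends some point of $R_i$ into $\R^k$. Comparing with a point of $\partial B(x_i,L\ell_i)$, we find that $\dist(S_ix_i,\R^k)\le5L\ell_i$. After composing $\Phi_i$ with a translation parallel to $\R^k$, we may therefore write
$$S_iz=T_ix_i+b_i+e^{A_i}(z-x_i),$$
where $|b_i|\le7L\ell_i$, and $A_i$ is skew-symmetric with $\|A_i\|\le\pi$.

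Choose a smooth function $\psi_i$ which equals $1$ on $B(x_i,2L\ell_i)$ and vanishes outside $B(x_i,\rho_i)$, with $|\nabla\psi_i(z)|\le4/(|z-x_i|\log M)$. Set
$$\Theta_i(z):=T_ix_i+\psi_i(z)\,b_i+e^{\psi_i(z)A_i}(z-x_i).$$
The derivative of $\Theta_i$ differs from the rotation $e^{\psi_i(z)A_i}$ by at most $30/\log M<\eps$. So $\Theta_i$ is $\eps$-rigid. Now define
$$\Phi:=\begin{cases}
\Phi_i&\text{on }B(x_i,2L\ell_i),\\
\Theta_i&\text{on }B(x_i,2\rho_i)\setminus\overline B(x_i,L\ell_i),\\
\Phi_0&\text{outside }\bigcup_i\overline B(x_i,\rho_i).
\end{cases}$$
These open sets cover $\R^n$, and the definitions agree on their overlaps. Hence $\Phi$ is $\eps$-rigid, with the same $\eps$. By \eqref{evitali},
$$\sigma(F\cap\Phi^{-1}(\R^k))\ge c(ML)^{-k}\eta\,\delta_{j-1}(\eta/4)\,\sigma(Q).$$
The two cases together prove $H(j)$, with $L_j=10ML_{j-1}$.
\end{proof}

\section{Conclusion of the proofs of Theorem \ref{tUR} and Corollary \ref{cpure}}\label{sdirect}

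The proof of the next lemma is a perturbation argument, which we defer to Appendix \ref{app}.

\begin{lemma}\label{lfill}
There is $\eps_0=\eps_0(n)\in(0,1)$ with the following property. If $\varphi:\R^k\to\R^n$ is $(1+\eps_0)$-bi-Lipschitz, then there is a minimal immersion $f:\HH^{k+1}\to\HH$ such that
\begin{equation}\label{eclose}
d\big(f(z,t),(\varphi(z),t)\big)\le1,\qquad z\in\R^k,\ t>0 .
\end{equation}
The induced metric $g$ is $2$-bi-Lipschitz to the hyperbolic metric, and its sectional curvatures lie in $[-2,-1/2]$.
\end{lemma}

By \eqref{eclose}, $f$ is proper, so $\Sigma=(\HH^{k+1},g)$ is a minimal submanifold in our sense. By \eqref{eclose} and Lemma \ref{lexit}, $B_t$ converges to a point of $\R^k$. If $\tilde\omega^q$ is the law of that point, then $\omega^q=\varphi_*\tilde\omega^q$. For a cube $I\subset\R^k$ with center $z_I$ and side $\ell(I)$, let $p_I:=(z_I,\ell(I))$.

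\begin{lemma}\label{lainfty}
For every cube $I_0\subset\R^k$ and every Borel set $A\subset I_0$,
$$\tilde\omega^{p_{I_0}}(A)\ge c\,\big(|A|/|I_0|\big)^C .$$
\end{lemma}

\begin{proof}
Let $I$ be a dyadic subcube of $I_0$, and let $I'$ be $I$ or one of its children. Apply \eqref{eexit} at the pole $(z_{I'},c\ell(I'))$, with $c$ small, and use Harnack's inequality. This gives the first bound below, and Lemma \ref{lfrost} gives the second:
\begin{equation}\label{elocal}
\tilde\omega^{p_I}(I')\ge c,\qquad\tilde\omega^{p_I}(A')\le C|A'|/|I|\quad\text{for }A'\subset I .
\end{equation}

We now use the following result of Anderson and Schoen \cite{AS} and Ancona \cite{A}. Consider a complete simply connected manifold with curvature in $[-2,-1/2]$. Its Martin boundary is its sphere at infinity. If $q$ lies within distance $R$ of the geodesic ray from $p$ to $\xi$, and $q$ is at distance at least $1$ from $p$, then the Martin kernel $(d\tilde\omega^q/d\tilde\omega^p)(\xi)$ is comparable to the reciprocal of the Green function at $(p,q)$. The constants depend only on $R$ and the dimension.

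Take $p=p_{I_0}$ and $q=p_I$, and write $\tilde\omega=\tilde\omega^p$. Hyperbolic geodesics are uniform quasi-geodesics for $g$. So the sphere at infinity is $\R^k\cup\{\infty\}$, and $q$ lies within a bounded distance of the ray from $p$ to any $\xi\in I$. Thus $d\tilde\omega^q/d\tilde\omega$ is comparable to a constant on $I$. (If $q$ is close to $p$, this is Harnack's inequality.) From \eqref{elocal} we deduce
$$\tilde\omega(I')\ge c\,\tilde\omega(I),\qquad\tilde\omega(A')\le C\,\frac{|A'|}{|I|}\,\tilde\omega(I)\quad\text{for }A'\subset I .$$
In particular, there is $\gamma\in(0,1)$ such that any set of Lebesgue density greater than $\gamma$ in $I$ carries at least half of $\tilde\omega(I)$.

The rest is the usual Calder\'on-Zygmund argument. Suppose that $0<|A|\le\gamma|I_0|$. Let $A^*$ be the union of the parents of the maximal dyadic cubes in which $A$ has density greater than $\gamma$. Then $|A^*|\ge|A|/\gamma$ and $\tilde\omega(A^*)\le C\tilde\omega(A)$. After at most $C\log(|I_0|/|A|)$ repetitions we reach a set of density greater than $\gamma$ in $I_0$. Its measure is at least $\tilde\omega(I_0)/2\ge c$, and the lemma follows.
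\end{proof}

\begin{proof}[Proof of Theorem \ref{tUR}]
It is clear that (2) implies (3), and we proved in Section \ref{sconv} that (3) implies (1). Assume (1), and let $F\subset\Delta(x,r)$ satisfy $\sigma(F)\ge\eta r^k$. There is $Q_0\in\dd$ with $\ell(Q_0)\approx r$ and $\sigma(F\cap Q_0)\gtrsim\eta\sigma(Q_0)$. By Proposition \ref{pbp}, there is a $(1+\eps_0)$-bi-Lipschitz map $\varphi$ such that $A:=\varphi^{-1}(F)$ satisfies $|A|\ge c(\eta)r^k$. Since $\diam A\le4r$, the set $A$ lies in a cube $I_0$ of side $8r$.

Let $\Sigma$ be given by Lemma \ref{lfill}. By Lemma \ref{lainfty}, $\omega^{p_{I_0}}(F)\ge c(\eta)$. By \eqref{eclose} and continuity, there is a point $p=(z_{I_0},t)$, with $r/e\le t\le er$, whose image has height exactly $r$. Harnack's inequality gives $\omega_*^r(F)\ge\omega^p(F)\ge c(\eta)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cpure}]
Suppose that $A$ is purely unrectifiable, and let $\Sigma$ and $p$ be given. After a dilation, $p$ has height $1$. With $F$ as in Theorem \ref{tstruct}, we have $H^k(A\cap F)=0$ and $\omega^p(A\setminus F)=0$. Hence $\omega^p(A)=0$.

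If $A$ is not purely unrectifiable, it meets some $k$-dimensional $C^1$ submanifold in a set of positive measure \cite[Theorem 15.21]{M}. The same is then true of some $\eps_0$-Lipschitz graph over a $k$-plane. This graph is a $(1+\eps_0)$-bi-Lipschitz image of $\R^k$. Lemmas \ref{lfill} and \ref{lainfty} provide $\Sigma$ and $p$ with $\omega^p_\Sigma(A)>0$.
\end{proof}

\appendix

\section{Minimal submanifolds bounded by nearly flat surfaces}\label{app}

We prove Lemma \ref{lfill}. Let $\varphi$ be $(1+\eps)$-bi-Lipschitz. We write $o(1)$ for quantities which tend to $0$ with $\eps$, uniformly in $\varphi$ and in the point of $\HH^{k+1}$.

\subsection{An approximate solution}
Fix an even function $\psi\in C_c^\infty(\R^k)$ of integral $1$, and set
$$\Psi(z,t):=\Big(\int\varphi(z+tw)\,\psi(w)\,dw,\ t\Big).$$
If $\varphi$ is an affine isometry, then $\Psi(z,t)=(\varphi(z),t)$ is a totally geodesic isometric embedding. The construction commutes with the rescalings $\varphi\mapsto(\varphi(z_0+t_0\,\cdot)-\varphi(z_0))/t_0$, which act by isometries on both hyperbolic spaces. As $\eps\to0$, any sequence of rescaled maps has a subsequence converging locally uniformly to a linear isometry. The corresponding maps $\Psi$ then converge in $C^\infty_{\rm loc}$.

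It follows that, on every unit ball of $\HH^{k+1}$, the map $\Psi$ is $o(1)$-close in $C^5$ to a totally geodesic isometric embedding. It also follows that $d(\Psi(z,t),(\varphi(z),t))=o(1)$. In particular, $\Psi$ is an immersion whose induced metric is complete. This metric and the normal connection have uniformly bounded geometry. We use the H\"older spaces $C^{j,1/2}$ of normal fields along $\Psi$, with norms $\|\cdot\|_j$ taken uniformly over unit balls.

\subsection{The linear problem}
Let $J:=\Delta^\perp-(k+1)$, where $\Delta^\perp$ is the Laplacian of the normal connection. We claim that $J:C^{2,1/2}\to C^{0,1/2}$ has a uniformly bounded inverse.

Given $h$, solve $Jv=h$ on a large ball with zero boundary values. This is possible because $-J$ is coercive. We have
\begin{equation}\label{emax}
\tfrac12\Delta|v|^2\ge(k+1)|v|^2-|h|\,|v| ,
\end{equation}
where $\Delta$ is the Laplacian of the metric induced by $\Psi$. The maximum principle gives $\sup|v|\le\sup|h|$. By the interior Schauder estimates, we may let the ball exhaust the manifold. We obtain a global solution with $\|v\|_2\le C\|h\|_0$. A bounded solution of $Jv=0$ vanishes, by \eqref{emax} and the Omori-Yau maximum principle. This proves the claim.

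\subsection{The nonlinear problem}
For $\|v\|_2$ small, $f_v:=\exp_\Psi v$ is an immersion. Transport its mean curvature vector (the trace of the second fundamental form) back to $\Psi$ along the normal geodesics, and project it onto the normal space of $\Psi$. Call the result $\mathcal H(v)$. The two normal spaces are close, so $f_v$ is minimal exactly when $\mathcal H(v)=0$.

In local frames, $\mathcal H(v)$ is a smooth function of the $2$-jet of $v$. Its coefficients are $o(1)$-close to those of the totally geodesic case. In that case $\mathcal H(0)=0$, and the linearization at $0$ is the Jacobi operator $\Delta^\perp-(k+1)$. Consequently
$$\mathcal H(v)=\mathcal H(0)+Jv+\mathcal N(v),$$
where $\|\mathcal H(0)\|_0=o(1)$, $\mathcal N(0)=0$, and
$$\|\mathcal N(v)-\mathcal N(w)\|_0\le C\big(o(1)+\|v\|_2+\|w\|_2\big)\,\|v-w\|_2 .$$
For small $\eps$, the map $v\mapsto-J^{-1}(\mathcal H(0)+\mathcal N(v))$ is therefore a contraction of a small ball. Its fixed point satisfies $\|v\|_2=o(1)$, and is smooth by elliptic regularity.

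The immersion $f=f_v$ is minimal and satisfies \eqref{eclose}. Its induced metric is $(1+o(1))$-bi-Lipschitz to the hyperbolic metric, and its second fundamental form is $o(1)$. By the Gauss equation, its sectional curvatures are $-1+o(1)$. \qed

\end{document}
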